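\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{K\"ahler--Einstein metrics with cone angles beyond $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newtheorem{conj}{Conjecture}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\bC}{{\bf C}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cG}{{\cal G}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\id}{{\rm id}}
\newcommand{\dbd}{i\partial\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\hat{\beta}}

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n\geq 2$ and let $D\subset X$ be a smooth divisor. This paper concerns the equation
\begin{equation}\label{KE} \Ric(\omega)=\lambda\omega+2\pi(1-\beta)[D] \end{equation}
for arbitrary $\beta>0$, and the question of when its solutions have a cone singularity of angle $2\pi\beta$ along $D$. For an anticanonical divisor in a Fano manifold, with no holomorphic vector fields tangent to it, Donaldson \cite[Theorem 2]{Don} proved that the cone angle can be deformed as long as $0<\beta<1$. Our aim is to remove the restriction on $\beta$.

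We show that the angle can be deformed from any $\beta_0>0$, for any pair $(X,D)$ (Theorem 2). If $\lambda\leq0$ there is no further hypothesis, and if $\lambda>0$ we assume that the linearised equation has no kernel. When $\beta_0=1$ and $D$ is anticanonical even this is unnecessary: every K\"ahler--Einstein Fano manifold carries K\"ahler--Einstein cone metrics of all angles slightly {\it larger} than $2\pi$, along every smooth anticanonical divisor (Theorem 3). One might then hope that all solutions of (\ref{KE}) with continuous potential are cone metrics, as they are for $\beta<1$. We prove that this is false for every $\beta>3/2$ (Theorem 4). We do not decide whether it is true for $1<\beta\leq 3/2$.

For $\beta<1$ the subject is well developed. Song and Wang \cite{SW} showed that Donaldson's hypothesis on vector fields always holds. Existence and regularity are treated by Berman \cite{Ber}, Li and Sun \cite{LS}, Jeffres, Mazzeo and Rubinstein \cite{JMR}, Guenancia and P\u{a}un \cite{GP} and Chen and Wang \cite{CW}. The Schauder estimate of \cite{Don} was extended to normal crossings by Guo and Song \cite{GS} and by de Borbon and Edwards \cite{dBE}. For $\beta>1$ the volume form vanishes on $D$. Weak solutions of such equations go back to Yau \cite{Yau} and Ko\l odziej \cite{Kol}, linear Schauder estimates on the flat cone were found by Gui and Yin \cite{GY}, and there are branched covers and symmetric examples (see \cite{Chi}). But we know of no earlier result that describes the metric near $D$ for a general pair. There is a reason for this. When $\beta>1$, a metric uniformly equivalent to the flat cone in holomorphic co-ordinates can exist only if the normal sequence of $D$ splits (Section 5.1). So the co-ordinates have to be found along with the metric, and they vary non-holomorphically from point to point of $D$.

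Our method has its own precedents. We work with $C^0$ norms of potentials, using Savin's small perturbation theorem \cite{Sav} away from $D$ and barriers near $D$, and we absorb harmonic functions of low degree by changes of co-ordinates. This follows the scheme of Chiu and Sz\'ekelyhidi \cite{CS}, who treat limits of manifolds with bounded Ricci curvature. In our case there is no lower Ricci bound, and there are harmonic functions of subquadratic growth which are not pluriharmonic. What saves the argument is that all of these come from holomorphic shears. For $1/2<\beta<1$ linear shears, and the splitting condition, occur in de Borbon's study of curvature growth \cite{dB}. Our treatment of automorphisms follows the idea of Bando and Mabuchi \cite{BM}.

Section 2 contains a nonlinear Schauder estimate, valid for all angles. It rests on a decay property which is proved in Section 3. In Section 4 we pass to compact manifolds and deform the angle, with degree theory taking the place of the implicit function theorem. Section 5 contains the counterexamples and Section 6 discusses what is left open.

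\section{A Schauder estimate for all angles}

Take co-ordinates $(\zeta,\sigma)$ on $\bC\times\bC^{n-1}$ and put $S=\{\zeta=0\}$, $r=|\zeta|^{\beta}$, $\theta=\arg\zeta$. The function
$$Q=Q_\beta=|\zeta|^{2\beta}+|\sigma|^2$$
is a potential for the flat cone metric $dr^2+\beta^2r^2d\theta^2+|d\sigma|^2$. It has degree $2$ under the dilations $\delta_\rho(\zeta,\sigma)=(\rho^{1/\beta}\zeta,\rho\sigma)$. Let $B_\rho=\{r<\rho,\ |\sigma|<\rho\}$ and
$$[v]_\rho=\inf\Big\{\sup_{B_\rho}|v-h|\ :\ h \mbox{ pluriharmonic on } B_\rho\Big\}.$$
Norms written $C^\gamma$ refer to the Euclidean distance in $(\zeta,\sigma)$, with $\gamma=1$ meaning Lipschitz.

Let $u$ be a continuous plurisubharmonic (psh) function. We write $\det u$ for the density of its Monge--Amp\`ere measure, normalised to be $\det(u_{i\bar j})$ when $u$ is smooth, and $m(u)=(\det u)^{1/n}$. We use the basic Bedford--Taylor theory \cite{GZ}: the comparison principle, the Dirichlet problem on a ball, continuity under uniform convergence, and the mixed Monge--Amp\`ere inequalities. The last include $m(u+v)\geq m(u)+m(v)$, read as an inequality between measures. We also use Savin's theorem \cite{Sav}, in the following form (see \cite[Theorem 2.8]{YL} and \cite{CX}). It is needed only when $f=0$ or $w=|z|^2$.

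\

\noindent{\bf (S)} {\it Let $w$ be smooth and strictly psh on the closed unit ball and let $0<\gamma<1$. There are $\eps_0,C>0$, depending only on $n,\gamma$, bounds for finitely many derivatives of $w$ and a lower bound for $\dbd w$, with this property. If $u$ is continuous and psh, $\det u=e^f\det w$ and $\|u-w\|_{C^0}+\|f\|_{C^\gamma}\leq\eps\leq\eps_0$, then $\|u-w\|_{C^2}\leq C\eps$ on the ball of radius $1/2$.}

\

Fix $\beta_0>0$ and $0<\alpha<\min(1,1/\beta_0)$ such that $\beta_0(1+\alpha)$ is not an integer. Let $N$ be the integer part of $\beta_0(1+\alpha)$, and let $\cG$ be the Lie group of maps
$$\Phi(\zeta,\sigma)=(a\zeta,\ A\sigma+p(\zeta)),\qquad a>0,\quad A\in GL(n-1,\bC),\quad p(\zeta)=\sum_{k=1}^Np_k\zeta^k .$$
Write $|\Phi-\id|$ for the largest of $|a-1|,|A-I|,|p_k|$. We call $\Phi$ {\it unimodular} if $a^\beta|\det A|=1$, which means that $\det(Q\circ\Phi)=\det Q$.

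\begin{thm}
Let $\gamma\in(0,1]$ satisfy $\alpha<\gamma\min(1,1/\beta_0)$. There are $\eta,C>0$ such that the following holds when $|\beta-\beta_0|\leq\eta$ and $0<\eps\leq\eta$. Let $u$ be continuous and psh on $B_1$, with
$$\det u=e^f\det Q,\qquad [u-Q]_1\leq\eps,\qquad \|f\|_{C^\gamma(B_1)}\leq\eps .$$
\begin{enumerate}
\item[(i)] For $|y|\leq1/2$ put $u^y(\zeta,\sigma)=u(\zeta,y+\sigma)$. There is $\Psi_y\in\cG$ with $|\Psi_y-\id|\leq C\eps$ and
$$[u^y\circ\Psi_y-Q]_\rho\leq C\eps\rho^{2+\alpha}\qquad(0<\rho\leq1/8).$$
\item[(ii)] There is a homeomorphism $\Theta(\zeta,y)=(\zeta,y+O(\eps|\zeta|))$ from $B_{1/100}$ onto a neighbourhood of $0$, which is a diffeomorphism off $S$, such that the metric $g$ defined by $u$ satisfies
\begin{equation}\label{edge}
\Theta^*g=b(y)\,(dr^2+\beta^2r^2d\theta^2)+H_y(dy)+O(\eps r^\alpha).
\end{equation}
Here the function $b$ and the Hermitian forms $H_y$ are within $C\eps$ of $1$ and $I$ in $C^\alpha$, and the error is measured in the flat cone metric.
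\end{enumerate}
\end{thm}

In \cite{Don} the co-ordinates are fixed and the exponent has to be less than $\beta^{-1}-1$, a range which is empty for $\beta\geq1$. It is the shears $p$ that remove this limit.

The proof is an iteration of the next Proposition. Fix $0<\kappa<\min(1,\beta_0)$ and put $W=|\zeta|^{(2\kappa-2)/n}$. For $\beta$ near $\beta_0$ we have $1+m(Q)\leq CW$ on $B_1$.

\begin{prop}
There are $\vartheta\in(0,1/20)$ and $\eta_1,C>0$ with this property. Suppose that $|\beta-\beta_0|\leq\eta_1$, $0<\eps\leq\eta_1$, and that $u$ is continuous and psh on $B_1$ with
$$[u-Q]_1\leq\eps,\qquad |m(u)-m(Q)|\leq\eta_1\eps W.$$
Then there is a unimodular $\Phi\in\cG$ with $|\Phi-\id|\leq C\eps$ and
$$[u\circ\Phi-Q]_{2\vartheta}\leq\tfrac12\eps\vartheta^{2+\alpha}.$$
If $u$ is even in $\zeta$, the polynomial $p$ in $\Phi$ can be taken to be even.
\end{prop}

We postpone the proof to Section 3 and deduce Theorem 1.

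\

\noindent{\bf Proof of (i).} Translate so that $y$ is the origin; this changes $Q$ by a pluriharmonic function. The conjugation $\Phi\mapsto\delta_\rho\Phi\delta_\rho^{-1}$ fixes $a$ and $A$ and multiplies $p_k$ by $\rho^{1-k/\beta}$. So for $\rho\leq1$ it multiplies $|\Phi-\id|$ by at most $\rho^{-\alpha_1}$, where $\alpha_1=\max(0,N/\beta-1)$. For $\beta$ near $\beta_0$ the difference $\alpha-\alpha_1$ has a positive lower bound.

Put $\rho_j=\vartheta^j/4$ and $\eps_j=L\eps\vartheta^{j\alpha}$, with $L$ large. We construct $\Psi_j\in\cG$ such that
$$u_j=\rho_j^{-2}\,u\circ\Psi_j\circ\delta_{\rho_j}$$
is defined on $B_1$ and satisfies
$$[u_j-Q]_1\leq\eps_j,\qquad \det u_j=e^{f_j}\det Q,\qquad f_j=f\circ\Psi_j\circ\delta_{\rho_j}-f(0).$$
We start with $\Psi_0(\zeta,\sigma)=(e^{-f(0)/2\beta}\zeta,\sigma)$. As long as $|\Psi_j-\id|\leq1/10$, the map $\Psi_j\circ\delta_{\rho_j}$ has Lipschitz constant at most $C\rho_j^{\min(1,1/\beta)}$. Hence
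\begin{equation}\label{fj}\|f_j\|_{C^\gamma(B_1)}\leq C\eps\rho_j^\alpha,\end{equation}
with $C$ independent of $L$. For large $L$ this gives $|m(u_j)-m(Q)|\leq\eta_1\eps_jW$. Proposition 1 then supplies $\Phi_j$, and we set
$$\Psi_{j+1}=\Psi_j\circ(\delta_{\rho_j}\Phi_j\delta_{\rho_j}^{-1}).$$
Thus $u_{j+1}=\vartheta^{-2}u_j\circ\Phi_j\circ\delta_\vartheta$, which has the required properties. The new factor is within $CL\eps\vartheta^{j(\alpha-\alpha_1)}$ of the identity. These numbers are summable. So if $\eta$ is small the construction never stops, and $\Psi_j$ converges to some $\Psi$ with $|\Psi-\id|\leq C\eps$.

We have $\Psi\delta_{\rho_j}=\Psi_j\delta_{\rho_j}E_j$, where $E_j=\prod_{i\geq0}\delta_{\vartheta^i}\Phi_{j+i}\delta_{\vartheta^i}^{-1}$, and the same summation gives $|E_j-\id|\leq C\eps_j$. Therefore $[u_j\circ E_j-Q]_{1/2}\leq C\eps_j$. This is (i) for $\rho=\rho_j/2$, and the intermediate radii follow.

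\

\noindent{\bf Proof of (ii).} In the original co-ordinates the model at $y$ is
$$M_y=Q\circ\Psi_y^{-1}(\zeta,\sigma-y)=b(y)r^2+H_y(\sigma-y-P_y(\zeta)),\qquad P_y(\zeta)=\sum_{k=1}^NP_k(y)\zeta^k,$$
where $b-1$, $H_y-I$ and $P_k$ are $O(\eps)$. By (i), for $\rho\leq1/16$ the function $u-M_y$ is within $C\eps\rho^{2+\alpha}$ of a pluriharmonic function on
$$\Omega_y(\rho)=\{r<\rho,\ |\sigma-y-P_y(\zeta)|<\rho\}.$$

We first compare the models at two points $y,y'$ with $t=4|y-y'|\leq1/16$. Write $q=P_y-P_{y'}=\sum q_k\zeta^k$ and $\mu(\rho)=\sum|q_k|\rho^{k/\beta-1}$. Suppose that $t\leq\rho\leq1/16$ and $\mu(\rho)\leq1/4$. Then $\Omega_y(\rho/2)\subset\Omega_{y'}(\rho)$. In terms of $\xi=\sigma-y-P_y(\zeta)$ we have, modulo pluriharmonic functions,
$$M_{y'}-M_y=(b(y')-b(y))r^2+(H_{y'}-H_y)(\xi)+2{\rm Re}\,H_{y'}(q(\zeta),\xi)+H_{y'}(q(\zeta)).$$
On $\Omega_y(\rho/2)$ this is within $C\eps\rho^{2+\alpha}$ of a pluriharmonic function. Take Fourier components for the torus which rotates $\zeta$ and $\xi$ separately. A pluriharmonic function on $\Omega_y(\rho/2)$ has no component of weight $(k,-1)$ with $k\geq1$, and its invariant component is constant. The weights $(k,-1)$, and then the weight $(0,0)$, give
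$$\mu(\rho)\leq C\eps\rho^\alpha,\qquad |b(y')-b(y)|+|H_{y'}-H_y|\leq C\eps\rho^\alpha.$$
In particular $\mu(\rho)\leq1/8$. Since $\mu(1/16)\leq C\eps$, continuity in $\rho$ shows that these bounds hold down to $\rho=t$. So $b$ and $H$ are as claimed, and
\begin{equation}\label{Pk}|P_k(y)-P_k(y')|\leq C\eps|y-y'|^{e_k},\qquad e_k=1+\alpha-k/\beta\in(0,1).\end{equation}

Next take a point with $0<r\leq1/100$ and $|\sigma-y-P_y(\zeta)|\leq r$. In the co-ordinates given by $\Psi_y\circ\delta_{8r}$ it lies in $B_{1/2}$, at a definite distance from $S$. On a ball of fixed size around it we use $(\zeta^\beta,\sigma)$ as co-ordinates and apply (S). The hypotheses hold by (i) and the argument for (\ref{fj}). We find that, at this point,
\begin{equation}\label{pt} g=b(y)(dr^2+\beta^2r^2d\theta^2)+H_y\big(d\sigma-P_y'(\zeta)d\zeta\big)\end{equation}
with relative error $O(\eps r^\alpha)$.

Finally, let $P_k^r$ be the mollification of $P_k$ at scale $r$ and define
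$$\Theta(\zeta,y)=\Big(\zeta,\ y+\sum_kP_k^r(y)\zeta^k\Big),\qquad r=|\zeta|^\beta.$$
By (\ref{Pk}) we have $|P_k^r-P_k|+r|\nabla_{y,r}P_k^r|\leq C\eps r^{e_k}$, and $r^{e_k}|\zeta|^k=r^{1+\alpha}$. So for fixed $\zeta$ the second component of $\Theta$ is $C^1$-close to the identity. Thus $\Theta$ is a homeomorphism onto an open set and a diffeomorphism off $S$. The point $\Theta(\zeta,y)$ lies in the region where (\ref{pt}) holds. Since $|d\zeta/\zeta|\leq C/r$ in the flat cone metric, the pull-back of $d\sigma-P'_y(\zeta)d\zeta$ at $(\zeta,y)$ is
$$dy+\sum_k\zeta^kdP_k^r+\sum_k k(P_k^r-P_k)\zeta^{k-1}d\zeta=dy+O(\eps r^\alpha).$$
This proves (\ref{edge}).

\section{Harmonic approximation}

We need two lemmas for the proof of Proposition 1. Throughout, the Laplacian of a K\"ahler metric is the trace of $\dbd$.

\begin{lem}
Let $w_j$ be smooth functions on an open set in $\bC^n$, converging in $C^\infty_{\rm loc}$ to a strictly psh function $w$. Let $\eps_j\to0$ and let $u_j=w_j+\eps_jv_j$ be continuous and psh with $\det u_j=e^{\eps_jf_j}\det w_j$, where $v_j$ and $f_j$ are locally uniformly bounded. Then, along a subsequence, $v_j\to v$ locally uniformly, $f_j\to f$ weakly, and $\Delta_wv=f$.
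\end{lem}

To prove this, take a ball of small radius $t$ in a fixed compact set. Solve $\det\tilde u_j=\det w_j$ on it with the boundary values of $u_j$. Comparison, after adding multiples of $|z-z_0|^2-t^2$, gives $|\tilde u_j-u_j|\leq C\eps_jt^2$. For large $j$ we can rescale and apply (S), to get $|\nabla(\tilde u_j-w_j)|\leq C\eps_j/t$ on the ball of radius $t/2$. So $v_j$ oscillates by at most $Ct$ on the ball of radius $t^2$, once $j\geq j(t)$. Hence the $v_j$ are equicontinuous. The equation for $v$ is the limit of
$$\eps_j^{-1}(e^{\eps_jf_j}-1)(\dbd w_j)^n=\dbd\Big(v_j\sum_{a=0}^{n-1}(\dbd u_j)^a\wedge(\dbd w_j)^{n-1-a}\Big).$$

The second lemma is a standard expansion; compare \cite{GY}, \cite{dBE}.

\begin{lem}
Let $\beta=\beta_0$. There are $\alpha'>\alpha$ and $C_1$ with this property. If $\Delta_Qv=0$ and $|v|\leq2$ on $B_1\setminus S$, then $v$ extends continuously to $B_1$ and
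$$\big[\,v-br^2-H(\sigma)-2{\rm Re}\langle p(\zeta),\sigma\rangle\,\big]_\rho\leq C_1\rho^{2+\alpha'}\qquad(\rho\leq1/10).$$
Here $H$ is a Hermitian form, $b+{\rm tr}\,H=0$, $p=\sum_{k=1}^Np_k\zeta^k$, and all the coefficients are bounded by $C_1$. If $v$ is even in $\zeta$ then so is $p$.
\end{lem}

In the co-ordinates $(re^{i\theta},\sigma)$ the cone metric is uniformly equivalent to the Euclidean metric, and $S$ has capacity zero. So $v$ is a weak solution across $S$. By De Giorgi--Moser theory, weak solutions are continuous and are locally bounded in terms of their $L^2$ norms. The link of the cone has discrete spectrum, so on $\{Q<1/2\}$ we can write $v$ as an orthogonal sum of homogeneous harmonic functions. Let $2+\alpha'$ be the first degree above $2+\alpha$. The sum of the terms of degree greater than $2+\alpha$ is $O(\rho^{2+\alpha'})$ on $B_\rho$, first in mean square and then pointwise.

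It remains to list the terms of degree $d\leq2+\alpha$. Difference quotients show that the $\sigma$-derivatives of a weak solution are locally bounded weak solutions. For a homogeneous solution those of order greater than $d$ must vanish, so it is a polynomial in $\sigma,\bar\sigma$. Consider its Fourier mode $e^{ik\theta}$, with $k\geq0$, and let $l$ be the degree of this mode in $\sigma,\bar\sigma$. The top coefficients are harmonic on the two-dimensional cone, so they are multiples of $\zeta^k$ and $d=l+k/\beta_0$. Solving for the lower coefficients in turn, we see that the mode is $\zeta^k$ times a polynomial in $r^2,\sigma,\bar\sigma$ of weighted degree $l$. Since $\alpha<\min(1,1/\beta_0)$, either $k=0$ and $l\leq2$, or $k\geq1$ and $l\leq1$. Modulo pluriharmonic functions, the first case gives $br^2+H(\sigma)$ with $b+{\rm tr}\,H=0$. The second gives the functions $\zeta^k\bar\sigma_a$ with $k\leq N$. This proves the Lemma.

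\

\noindent{\bf Proof of Proposition 1.} Choose $\vartheta$ so that $C_1(3\vartheta)^{2+\alpha'}\leq\frac14\vartheta^{2+\alpha}$ and $3\vartheta\leq1/10$, and take $C$ large compared with $C_1$. If no $\eta_1$ works, we have counterexamples $u_j,\beta_j,\eps_j$ with $\eta_1=1/j$. Write $Q_j=Q_{\beta_j}$. After subtracting pluriharmonic functions,
$$u_j=Q_j+\eps_jv_j,\qquad|v_j|\leq2,$$
and by averaging we can take $v_j$ even if $u_j$ is. By Lemma 1 we may assume that $v_j$ converges, locally uniformly off $S$, to a function $v$ as in Lemma 2. The main point is that the convergence is {\it uniform} on $B_{1/2}$.

Take $|y|\leq1/2$, $t\leq1/4$, $K=16/t^2$, and put
$$Q^y=|\zeta|^{2\beta_j}+|\sigma-y|^2,\qquad \tilde u=Q^y+\eps_jv_j,\qquad\psi=\Lambda|\zeta|^{2\kappa}+\tfrac12|\sigma-y|^2.$$
Then $\tilde u-u_j$ is pluriharmonic. We fix $\Lambda\geq1$ so that $m(\psi)\geq m(Q_j)+2W$. For large $j$ we have $K\eps_j<1$ and
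$$m\big((1-K\eps_j)Q^y+K\eps_j\psi\big)\geq m(\tilde u),\qquad m\big((1-K\eps_j)\tilde u+K\eps_j\psi\big)\geq m(Q^y).$$
By the comparison principle, each of the functions
$$K(\psi-Q^y)-v_j,\qquad K(\psi-Q^y)+(1-K\eps_j)v_j$$
attains its maximum over $R=\{|\zeta|\leq\tau,\ |\sigma-y|\leq t\}$ on the boundary. Take $\tau$ so small that $K\Lambda\tau^{2\kappa}\leq1$. The function $K(\psi-Q^y)$ is at most $K\Lambda\tau^{2\kappa}$ on $R$. It is nonnegative where $\sigma=y$, and at most $-7$ where $|\sigma-y|=t$. So both maxima lie on the face $|\zeta|=\tau$. It follows that, for $|\zeta|\leq\tau$, the number $v_j(\zeta,y)$ is within $2K\Lambda\tau^{2\kappa}$ of the interval of values of $v_j$ on that face. On the face we know that $v_j\to v$. Since $v$ is uniformly continuous on compact sets, choosing first $t$ and then $\tau$ small proves the uniform convergence.

Now take $b,H,p$ from Lemma 2, regard $H$ as a Hermitian matrix, and define
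$$\Phi_j(\zeta,\sigma)=\big(e^{-\eps_jb/2\beta_j}\zeta,\ e^{-\eps_jH/2}\sigma-\eps_jp(\zeta)\big).$$
This is unimodular because $b+{\rm tr}\,H=0$, and $|\Phi_j-\id|\leq C\eps_j$. Uniformly on $B_{1/4}$ we have
$$\eps_j^{-1}(u_j\circ\Phi_j-Q_j)\to v-br^2-H(\sigma)-2{\rm Re}\langle p(\zeta),\sigma\rangle .$$
By the choice of $\vartheta$, the map $\Phi_j$ satisfies the conclusion of the Proposition for large $j$. This contradiction completes the proof.

\section{Application to K\"ahler--Einstein metrics}

\subsection{Global set-up}

Let $s$ be a section of ${\cal O}(D)$ defining $D$, and fix a Hermitian metric on ${\cal O}(D)$ with curvature form $\chi$. Let $\omega_0$ be a K\"ahler form with
\begin{equation}\label{class}\lambda[\omega_0]=2\pi\big(c_1(X)-(1-\beta)c_1(D)\big),\end{equation}
and write $\Ric(\omega_0)=\lambda\omega_0+(1-\beta)\chi+\dbd F$. For $\omega=\omega_0+\dbd\phi$, equation (\ref{KE}) becomes
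\begin{equation}\label{MA}(\omega_0+\dbd\phi)^n=c\,|s|^{2\beta-2}e^{F-\lambda\phi}\omega_0^n,\end{equation}
with $c$ a positive constant. A continuous $\omega_0$-psh solution defines a {\it weak K\"ahler--Einstein metric}. Such a metric is smooth on $X\setminus D$ (\cite{Yau}, \cite[Appendix B]{BBEGZ}). We will use the following form of Ko\l odziej's theorems (\cite{Kol}, \cite{DD}, \cite{GZ}).

\

\noindent{\bf (K)} {\it Let $q>1$ and let $0\leq G\in L^q$ be nonzero. Then $(\omega_0+\dbd\psi)^n=e^\psi G\omega_0^n$ has a unique continuous $\omega_0$-psh solution, which decreases when $G$ increases. For some $\gamma>0$ it is bounded in $C^\gamma$, uniformly when $\|G\|_{L^q}$ and $\|G\|_{L^1}^{-1}$ are bounded and $\omega_0$ lies in a compact family of K\"ahler forms. Consequently $\psi\in C^0$ depends continuously on $\omega_0$ and on $G\in L^q$.}

\

We say that a weak K\"ahler--Einstein metric is {\it conical at} $x\in D$ if there are holomorphic co-ordinates $(\zeta,\sigma)$ centred at $x$, with $D=\{\zeta=0\}$, in which a local potential $u$ satisfies
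\begin{equation}\label{def}[u-Q_\beta]_\rho=o(\rho^2)\qquad(\rho\to0).\end{equation}
We call it a {\it K\"ahler--Einstein cone metric of angle $2\pi\beta$} if it is conical at every point of $D$. A smooth metric satisfies (\ref{def}) with $\beta=1$. For $\beta<1$ the notion agrees with that of \cite{Don}. Indeed, by \cite{GP} and \cite{JMR} every weak solution then lies in Donaldson's H\"older space. It has an expansion $a_0(\sigma)+{\rm Re}(a_1(\sigma)\zeta)+a_2(\sigma)r^2+o(r^2)$ with smooth coefficients, which gives (\ref{def}).

\begin{prop}
Let $\phi_j$ solve (\ref{MA}) with data $\beta_j,\lambda_j,\omega_{0,j},F_j$ converging (smoothly) to $\beta,\lambda,\omega_0,F$. Suppose that $\phi_j\to\phi$ uniformly and that the limit metric is conical at $x$. Then there is a neighbourhood of $x$ in $D$ at each point of which the metrics defined by $\phi_j$ are conical, for all large $j$. Near $x$ they have the form (\ref{edge}), for some $\alpha>0$.
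\end{prop}

By (K) the $\phi_j$ are bounded in $C^\gamma$. In the co-ordinates of (\ref{def}) we have potentials $u_j\to u$ with $\det u_j=e^{f_j}\det Q_{\beta_j}$, where $f_j$ is bounded in $C^\gamma$ and converges uniformly to some $f$. By (\ref{def}) and the continuity of the Monge--Amp\`ere operator, $f(0)=0$. So if we fix $\rho$ small and then take $j$ large, the function $\rho^{-2}u_j\circ\delta_\rho$ satisfies the hypotheses of Theorem 1. This proves the Proposition.

Taking a constant sequence, we see that (\ref{def}) has the expected geometric meaning: a K\"ahler--Einstein cone metric has the form (\ref{edge}) around each point of $D$. In particular the metric completion of $X\setminus D$ is homeomorphic to $X$, and the tangent cone at each point of $D$ is the flat cone of angle $2\pi\beta$. If $\beta\geq1$ then (\ref{pt}) gives $\omega\leq C\omega_0$, so $\phi$ is Lipschitz. We can then take $\gamma=1$, and (\ref{edge}) holds for every $\alpha<1/\beta$.

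\subsection{Two global lemmas}

Let $\omega=\omega_0+\dbd\phi$ be a weak K\"ahler--Einstein metric, with parameter $\beta_0$ and Laplacian $\Delta$.

\begin{lem}
A bounded function $h$ on $X\setminus D$ with $\Delta h\geq0$ is constant. A bounded solution of $\Delta h=ah$, with $a>0$ constant, is zero.
\end{lem}

For small $\delta>0$ and large $C$, the function $\varrho=\delta\log|s|^2-\phi-C$ is negative, tends to $-\infty$ at $D$, and has $\Delta\varrho\geq-n$. Multiplying by $(\varrho+k)_+$ and integrating gives $\int_{\{\varrho>-k\}}|\nabla\varrho|^2\omega^n=O(k)$. So the compactly supported functions $\chi_k=(1+\varrho/k)_+$ tend to $1$ and their Dirichlet integrals tend to $0$. We may assume $h\geq0$, and then $\int\chi_k^2|\nabla h|^2\leq4\int h^2|\nabla\chi_k|^2\to0$. For the second statement apply the first to $h^2$.

\

On $X$ we write $m(\psi)=((\omega_0+\dbd\psi)^n/\omega_0^n)^{1/n}$ and $W=|s|^{(2\kappa-2)/n}$, with $0<\kappa<\min(1,\beta_0)$.

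\begin{lem}
Let $\eps_j\to0$, and let $\phi_j$ and $\phi_j'=\phi_j+\eps_jv_j$ be continuous $\omega_0$-psh functions converging uniformly to $\phi$. Suppose that
$$m(\phi_j),\ m(\phi'_j)\leq CW,\qquad|m(\phi_j)-m(\phi'_j)|\leq C\eps_jW.$$
Then for each $\eta>0$ there is a neighbourhood $U$ of $D$ such that, for large $j$,
$$\sup_U|v_j|\leq\sup_{\partial U}|v_j|+\eta.$$
\end{lem}

For $U=\{|s|<\tau\}$ solve
$$m(\psi)^n=e^{\psi-\phi}\big(m(\phi)^n+1_U(4CW)^n\big).$$
Since $W^n\in L^q$ for some $q>1$, (K) shows that $\psi\to\phi$ uniformly as $\tau\to0$. Fix $\tau$ so that $|\psi-\phi|<\eta/4$ and $m(\psi)\geq3CW$ on $U$. Then
$$m\big((1-\eps_j)\phi_j+\eps_j\psi\big)\geq m(\phi_j)+2C\eps_jW>m(\phi'_j)\quad\mbox{on }U.$$
The inequality is strict, so by the comparison principle $\psi-\phi_j-v_j$ attains its maximum over $\overline U$ on $\partial U$. This gives the bound for $-v_j$. Exchanging $\phi_j$ and $\phi'_j$ gives the bound for $v_j$.

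\subsection{Deforming the cone angle}

\begin{thm}
Let $\beta_0>0$. Suppose that K\"ahler classes $\Omega_\beta$ and real numbers $\lambda_\beta$ satisfy (\ref{class}) and depend continuously on $\beta$ near $\beta_0$. Let $\omega\in\Omega_{\beta_0}$ be a K\"ahler--Einstein cone metric of angle $2\pi\beta_0$. If $\lambda_{\beta_0}>0$, assume that $(\Delta+\lambda_{\beta_0})h=0$ has no nonzero bounded solution on $X\setminus D$. Then for all $\beta$ close to $\beta_0$ there is a K\"ahler--Einstein cone metric of angle $2\pi\beta$ in $\Omega_\beta$.
\end{thm}

When $\beta_0<1$ and $D$ is anticanonical in a Fano manifold, the hypothesis on the kernel follows from the absence of vector fields tangent to $D$, by \cite[Proposition 8]{Don} and its proof. So Theorem 2 contains Donaldson's theorem.

At $\beta_0=1$ the Theorem gives cone metrics of all angles slightly above $2\pi$ along any smooth divisor when $K_X$ is ample. It does the same along any smooth ample divisor when $c_1(X)=0$, with $\lambda_\beta=\beta-1$. On a Fano manifold the kernel at $\beta_0=1$ comes from all the holomorphic vector fields on $X$, so a case such as a plane cubic needs the next result.

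\begin{thm}
Let $X$ be a Fano manifold of dimension $n\geq2$ with a smooth K\"ahler--Einstein metric, and let $D\in|-K_X|$ be smooth. There is $\delta>0$ such that, for $1<\beta<1+\delta$, there is a K\"ahler--Einstein cone metric of angle $2\pi\beta$ along $D$, with $\lambda=\beta$.
\end{thm}

Together with the known result for $\beta<1$ (\cite{Ber}, \cite{LS}), this gives existence for all $\beta\in(0,1+\delta)$. By Proposition 2 and the compactness of $D$, Theorems 2 and 3 follow from two statements about weak solutions.

\begin{prop}
Under the hypotheses of Theorem 2, equation (\ref{MA}) has solutions for all $\beta$ near $\beta_0$, converging uniformly to the potential $\phi$ of $\omega$ as $\beta\to\beta_0$.
\end{prop}

\begin{prop}
Under the hypotheses of Theorem 3, for all small $\eps>0$ equation (\ref{MA}) has a solution with $\lambda=\beta=1+\eps$. It lies within $C\eps$, in $C^0$, of a fixed compact family of smooth K\"ahler--Einstein potentials.
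\end{prop}

\noindent{\bf Proof of Proposition 3.} Choose $\omega_{0,\beta}\in\Omega_\beta$ and $F_\beta$ depending continuously on $\beta$, and write $\lambda=\lambda_{\beta_0}$. Fix $x_0\notin D$. Adding constants to $\phi$ and $F_\beta$, we can assume that $\phi(x_0)=0$ and $c=1$. For $h\in C^0(X)$ define $T_\beta(h)=\psi-\phi$, where
$$(\omega_{0,\beta}+\dbd\psi)^n=e^{\psi-(1+\lambda_\beta)(\phi+h-h(x_0))}|s|^{2\beta-2}e^{F_\beta}\omega_{0,\beta}^n.$$
By (K), the map $(\beta,h)\mapsto T_\beta(h)$ is continuous and is compact on bounded sets. If $T_\beta(h)=h$ then $\phi+h$ solves (\ref{MA}). The map $T=T_{\beta_0}$ has $T(0)=0$, and the monotonicity in (K) gives $\|T(h)\|\leq2|1+\lambda|\,\|h\|$.

We claim that for all small $\eps>0$,
\begin{equation}\label{odd}h-T(h)\neq t\big(-h-T(-h)\big)\qquad\mbox{when }\|h\|=\eps,\ 0\leq t\leq1.\end{equation}
Suppose that equality holds for $h=\eps_jk_j$ and $t=t_j$, with $\|k_j\|=1$ and $\eps_j\to0$. The functions $v_j^\pm=\pm\eps_j^{-1}T(\pm\eps_jk_j)$ are uniformly bounded and
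\begin{equation}\label{comb}(1+t_j)k_j=v_j^++t_jv_j^-.\end{equation}
By Lemma 1 and (\ref{comb}) we may assume that $t_j$ converges and that $v_j^\pm\to v^\pm$, $k_j\to k$ locally uniformly on $X\setminus D$. The limits satisfy
$$\Delta v^\pm=v^\pm-(1+\lambda)(k-k(x_0)).$$
Using (\ref{comb}) again we get $(\Delta+\lambda)k=(1+\lambda)k(x_0)$.

This forces $k$ to be constant. If $\lambda\neq0$, then $k$ differs by a constant from a bounded element of the kernel of $\Delta+\lambda$, which vanishes by hypothesis or by Lemma 3. If $\lambda=0$, one of $\pm k$ is subharmonic and Lemma 3 applies. The equation now reads $\lambda k=(1+\lambda)k$, so $k=0$. Then $\Delta v^\pm=v^\pm$, so $v^\pm=0$. Lemma 4, applied to $\phi$ and $\phi\pm\eps_jv_j^\pm$, shows that $v_j^\pm\to0$ uniformly on $X$. This contradicts (\ref{comb}) and proves (\ref{odd}).

By (\ref{odd}), the maps $h\mapsto h-(1+t)^{-1}(T(h)-tT(-h))$ have no zeros on the sphere $\|h\|=\eps$. They join $\id-T$ to an odd map. By Borsuk's theorem the Leray--Schauder degree of $\id-T$ on the $\eps$-ball is odd. The degree is unchanged when we replace $T$ by $T_\beta$, with $\beta$ close enough to $\beta_0$, so $T_\beta$ has a fixed point in this ball. As $\eps$ is arbitrarily small, the Proposition follows.

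\

\noindent{\bf Proof of Proposition 4.} Take $\omega_0=\chi$ to be the K\"ahler--Einstein metric, so that $F=0$ for all $\beta$. We recall the standard picture (see \cite{BM}). The group ${\rm Aut}_0(X)$ is reductive, and the orbit $M$ of $\omega_0$ is a symmetric space, diffeomorphic to a Euclidean space by the exponential map at $\omega_0$. Each $g\in M$ has a potential $\phi_g$ with $\omega_g^n=e^{-\phi_g}\omega_0^n$. The tangent space $T_gM$ is the kernel of $\Delta_g+1$, with the $L^2$ inner product; let $\Pi_g$ be the orthogonal projection onto it. Along geodesics of $M$ we have $\ddot\phi=|\partial\dot\phi|^2$. Put
$$\ell_g=\log|s|^2-\phi_g,\qquad I(g)=\int_X\ell_g\,\omega_g^n.$$

\noindent{\it Step 1. The radial derivative of $I$ is positive on the boundary of a large ball ${\cal B}\subset M$.}

For $\xi\in T_gM$ we have $\int\xi\,\omega_g^n=0$ and $\Delta_g\xi=-\xi$. Also $\dbd\ell_g=2\pi[D]-\omega_g$. Hence
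\begin{equation}\label{dI}dI(\xi)=-\int_X\xi\ell_g\,\omega_g^n=2\pi n\int_D\xi\,\omega_g^{n-1}.\end{equation}
The second derivative along a geodesic is $2\pi n\int_D(|\partial\dot\phi|^2-|\partial_D\dot\phi|^2)\omega_g^{n-1}\geq0$. So $I$ is convex, and it is enough to show that $I\to\infty$ at infinity.

If $\omega_g=A^*\omega_0$ for an automorphism $A$, then
$$I(g)=\int_X\log|A_*s|^2\omega_0^n\geq\Big(\int_X\omega_0^n\Big)\log\|A_*s\|^2-C.$$
By the Hilbert--Mumford criterion \cite{GIT}, the map $A\mapsto A_*s$ is proper provided that $s$ has a component of positive weight for every nontrivial $\bC^*$-action on $X$. Given such an action, choose a fixed point at which all the weights $w_i$ on the tangent space are nonnegative, and linearise the action there. Write $s=f(z)\,\partial_1\wedge\dots\wedge\partial_n$. A monomial $z^\nu$ in $f$ has weight $\sum w_i-\sum\nu_iw_i$, and $\sum w_i>0$.

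Suppose that none of these weights is positive. Then $f(0)=0$ and, since $D$ is smooth, some $z_i$ occurs in $f$. This forces $w_j=0$ for $j\neq i$, and then every monomial of $f$ is divisible by $z_i$. So the generator of the action vanishes on an open subset of the connected divisor $D$, and hence on $D$. It defines a nonzero section of $TX\otimes K_X=\Omega_X^{n-1}$, which is impossible on a Fano manifold with $n\geq2$.

\

\noindent{\it Step 2. Linearisation.}

For $g\in{\cal B}$, $h\in C^0(X)$ and $\eps>0$, use (K) to define $v=v(g,h,\eps)$ by
\begin{equation}\label{veq}(\omega_g+\eps\dbd v)^n=e^{\eps(v+f)}\omega_g^n,\qquad f=\ell_g-(2+\eps)h.\end{equation}
If $v=h$ then $\phi_g+\eps h$ solves (\ref{MA}) with $\lambda=\beta=1+\eps$. Put $K_g=2(1-\Delta_g)^{-1}$ and $b_g=-(1-\Delta_g)^{-1}\ell_g$. We claim that for each $R$,
\begin{equation}\label{lin}\sup_{g\in{\cal B},\ \|h\|\leq R}\|v(g,h,\eps)-K_gh-b_g\|_{C^0}\to0\qquad(\eps\to0).\end{equation}

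First, $v$ is uniformly bounded. It is bounded below by (K), since $f$ is bounded above. The mixed Monge--Amp\`ere inequality gives $\Delta_gv\geq v+f$, so $v\leq-(1-\Delta_g)^{-1}f$. The right side is bounded because $f$ is bounded in every $L^q$.

Now take sequences $g_j\to g$, $h_j$ and $\eps_j\to0$, with corresponding solutions $v_j$. Passing to a subsequence, $h_j$ converges weakly and $K_{g_j}h_j+b_{g_j}$ converges uniformly to some $l$. By Lemma 1 we may assume that $v_j$ converges locally uniformly off $D$, to a bounded solution of the same linear equation as $l$. By Lemma 3 the limit is $l$. Given $\eta>0$, choose a smooth $l'$ with $|l-l'|<\eta$. Lemma 4 applies to $\phi_{g_j}+\eps_jl'$ and $\phi_{g_j}+\eps_jv_j$, because $1+|\log|s||\leq CW$. It gives $\limsup\|v_j-l'\|\leq2\eta$. So $v_j\to l$ uniformly, which proves (\ref{lin}).

\

\noindent{\it Step 3. A fixed point.}

The operator $K_g$ is compact on $C^0$ and self-adjoint on $L^2$, and its fixed space is $T_gM$. So $L_g=1-K_g+\Pi_g$ is invertible on $C^0$. Regard ${\cal B}$ as a closed Euclidean ball, with nearest-point retraction $\pi_{\cal B}$. Write $e=v(g,h,\eps)-K_gh$ and consider the map
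$$(g,h)\mapsto\big(\pi_{\cal B}(g-\Pi_ge),\ L_g^{-1}(1-\Pi_g)e\big).$$
By (\ref{lin}), for a fixed large $R$ and all small $\eps$ this maps ${\cal B}\times\{\|h\|\leq R\}$ to itself. By (K) it is continuous and compact, so Schauder's theorem gives a fixed point $(g,h)$.

If $g\in\partial{\cal B}$, then $\Pi_ge$ is a nonpositive multiple of the radial vector. But $\Pi_ge$ is close to $\Pi_gb_g=-\frac12\Pi_g\ell_g$, which equals $\frac12\nabla I$ by (\ref{dI}). For small $\eps$ this contradicts Step 1. So $g$ is an interior point and $\Pi_ge=0$. Applying $\Pi_g$ to $L_gh=e$ gives $\Pi_gh=0$, and then $h=K_gh+e=v$. This proves Proposition 4, and with it Theorem 3.

\section{New phenomena beyond $2\pi$}

\subsection{Holomorphic models}

For $\beta<1$ it is usual to require a cone metric to be uniformly equivalent to $\dbd Q_\beta$, in holomorphic co-ordinates around each point of $D$. Suppose that this holds with $\beta>1$, and take two overlapping charts $(\zeta,\sigma)$ and $(\zeta',\sigma')$. The length of $\partial/\partial\zeta$ tends to zero at $D$, and it is at least a multiple of $|\partial\sigma'/\partial\zeta|$. So $\partial\sigma'/\partial\zeta=0$ on $D$. The lines spanned by $\partial/\partial\zeta$ therefore fit together to give a holomorphic splitting of
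$$0\to TD\to TX|_D\to N_D\to0.$$
By a theorem of Van de Ven \cite{VdV}, there is no such splitting for a smooth hypersurface of degree $n+1$ in $\bC\bP^n$. So with that definition Theorem 3 would be false. The non-holomorphic map $\Theta$ in (\ref{edge}) cannot be avoided.

\subsection{Solutions which are not cone metrics}

\begin{thm}
For every $\beta>3/2$ there are a smooth projective surface $X$ and a smooth curve $D\subset X$, with $K_X$ and $K_X+(1-\beta)D$ ample, such that the unique weak K\"ahler--Einstein metric with $\lambda=-1$ is not conical at some point of $D$. At this point it satisfies (\ref{def}) with $2\beta-1$ in place of $\beta$, in co-ordinates in which $D$ is tangent to $\{\sigma=0\}$.
\end{thm}

The idea is to make two sheets of $D$ merge in the tangent cone. A merging of branches of a {\it singular} divisor, with angles less than $2\pi$, was constructed by de Borbon and Edwards \cite{dBE2}. For $\beta=2$ the effect can be seen directly, by pulling back the flat metric under Whitney's cusp map $(\zeta,\sigma)\mapsto(\zeta^3-3\zeta\sigma,\sigma)$.

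Let $\Sigma$ be a hyperelliptic curve of genus $\mathfrak g>\beta$. Choose maps $x,y:\Sigma\to\bC\bP^1$ of degree two, with $x$ branched over $0$ and $y$ unbranched over $0$ and $\infty$. Put $X=\Sigma\times\Sigma$, regard $x$ and $y$ as functions on the first and second factor, and let
$$D_\tau=\{x=\tau y\}.$$
At a singular point of $D_\tau$, with $\tau\neq0$, both $x$ and $y$ are critical. So $D_\tau$ is smooth for small $\tau\neq0$. The class $K_X+(1-\beta)D_\tau$ is a sum of pull-backs of classes of degree $2\mathfrak g-2\beta>0$, so it is ample. Choose product data in (\ref{MA}), invariant under the hyperelliptic involution of the first factor, and take $c=1$. By (K) the solutions $\phi_\tau$ are invariant, are bounded in $C^\gamma$, and converge uniformly to $\phi_0$ as $\tau\to0$. By uniqueness, $\phi_0$ is a sum of functions on the two factors.

Work near a point where $x=y=0$, with co-ordinates $x=\zeta^2$, $y=\sigma$. Put $\hb=2\beta-1>2$. For the rest of the proof $Q$, $B_\rho$, $\delta_\rho$ and $\cG$ refer to the parameter $\hb$. When $\tau=0$ the potential is $u'(\zeta)+u''(\sigma)$. Here $u''$ is smooth and strictly subharmonic, and $u'_{\zeta\bar\zeta}$ is $|\zeta|^{2\hb-2}$ times a positive continuous function. So after scaling $\zeta$ and $\sigma$ we have $[u'+u''-Q]_\rho=o(\rho^2)$.

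Given $\eps>0$, we dilate by a small $\rho$, take $\tau\neq0$ small, and scale $\sigma$ by a factor close to $1$. These operations multiply $\tau$ by a constant. We obtain a potential $u$ on $B_1$, even in $\zeta$, with
$$\det u=\hb^2|\zeta^2-\tau\sigma|^{2\beta-2}e^f,\quad f(0)=0,\quad [u-Q]_1\leq\eps,\quad\|f\|_{C^\gamma}\leq\eps,\quad0<|\tau|\leq\eps^2.$$

Put $\nu=\min(1-2/\hb,\ 2/\hb)$. This is positive precisely because $\beta>3/2$. Fix $0<\alpha<\min(\nu/2,\gamma/\hb)$ with $\hb(1+\alpha)$ not an integer. We repeat the iteration in the proof of Theorem 1(i), with $\rho_j=\vartheta^j$, $\Psi_0=\id$ and even polynomials $p$. The only change is that the maps $\Psi_j$ are normalised by $J(\Psi_j)=1$, where
$$J(\Psi)=a^{2\hb}|A|^2\,|1-\tau p_2/a^2|^{2\beta-2}.$$
The pull-back of $\zeta^2-\tau\sigma$ by $\Psi$ is $(a^2-\tau p_2)\zeta^2-\tau(A\sigma+O(\zeta^4))$. So this normalisation gives
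$$\det u_j=\hb^2\,\big|\zeta^2+O(|\tau|\rho_j^\nu)\big|^{2\beta-2}e^{f_j}\quad\mbox{on }B_1.$$
The function $|z|^{\beta-1}$ is H\"older continuous with exponent $1/2$ on bounded sets. Hence $|m(u_j)-m(Q)|\leq C\eps\rho_j^\alpha$, and Proposition 1 applies as before.

The map $\Phi_j$ is unimodular, and it changes $p_2/a^2$ by $O(\eps_j)$. So it changes $J$ by a factor $1+O(|\tau|\eps_j)$. We restore $J=1$ by composing $\Phi_j$ on the right with $(\zeta,\sigma)\mapsto(\zeta,c_j\sigma)$, where $c_j=1+O(|\tau|\eps_j)$. For the corrected map,
$$[u_j\circ\Phi_j-Q]_\vartheta\leq\tfrac12\eps_j\vartheta^{2+\alpha}+C|\tau|\eps_j\leq\eps_j\vartheta^{2+\alpha}$$
if $\eps$ is small. So the iteration continues, and we obtain $\Psi\in\cG$, with $p$ even, such that
\begin{equation}\label{ex}[u\circ\Psi-Q_{\hb}]_\rho\leq C\rho^{2+\alpha}.\end{equation}

In the co-ordinates given by $\Psi$, the curve $D=D_\tau$ is a graph $\sigma=O(\zeta^2)$. The disc $\{|\zeta|<t\}$ in $D$ lies in $B_{Ct^2}$, since $\hb>2$. By (\ref{ex}), the restriction of the potential to this disc is within $O(t^4)$ of a harmonic function. If the metric were conical at this point, the restriction would be within $o(t^2)$ of a positive multiple of $|\zeta|^2$ plus a harmonic function. The mean value property shows that these are incompatible. This proves Theorem 4.

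\

\noindent{\bf Remark.} The failure is metric and does not depend on our definition. By (\ref{ex}) and (S), the rescaled metrics converge on compact subsets of $\{\zeta\neq0\}$ to the flat cone of angle $2\pi(2\beta-1)$. Following the orbits of the dilations into the point, we see that the lower volume density there is at least $2\beta-1$. For a metric of the form (\ref{edge}) the density is $\beta$.

\section{Conjectural picture}

For a pair $(X,D)$ from Theorem 4, consider the set of parameters in $(0,\mathfrak g)$ for which the weak K\"ahler--Einstein metric is a cone metric. By Theorem 2 it is open and contains $(0,1]$. By Theorem 4 it is not the whole interval, so it is not closed. Thus beyond $2\pi$ the openness half of the continuity method survives, while the closedness half can fail even for negative Ricci curvature.

The number $3/2$ has a heuristic explanation. If $k$ sheets of the smooth curve $\sigma=\zeta^k$ merge, the resulting cone has parameter $k(\beta-1)+1$. The dilations of this cone pull the sheets together exactly when $k(\beta-1)+1>k$, that is, when $\beta>2-1/k$. The smallest of these thresholds, for $k\geq2$, is $3/2$. This suggests that Theorem 4 is sharp.

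\begin{conj}
If $D$ is smooth and $1<\beta<3/2$, every weak K\"ahler--Einstein metric is a cone metric of angle $2\pi\beta$.
\end{conj}

We have not proved this. The intervals of angles in Theorems 2 and 3 depend on $(X,D)$, and we have no lower bound for their length. By Theorem 1, it would be enough to find, at each point of $D$, a single small scale and co-ordinate system in which the potential is close to $Q$. For $\beta<1$ a lower Ricci bound is available for such questions, and we do not know a substitute. We also do not know whether, for anticanonical divisors, the hypothesis on the kernel in Theorem 2 can be dropped when $\beta_0>1$.

\begin{thebibliography}{99}
\bibitem{BM} S. Bando and T. Mabuchi, {\it Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987).
\bibitem{Ber} R. Berman, {\it A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics}, Adv. Math. 248 (2013).
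\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, {\it K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{dB} M. de Borbon, {\it Curvature growth and holomorphic splitting for K\"ahler metrics with cone singularities}, arXiv:2609.07494.
\bibitem{dBE} M. de Borbon and G. Edwards, {\it Schauder estimates on products of cones}, arXiv:2002.07668.
\bibitem{dBE2} M. de Borbon and G. Edwards, {\it Calabi--Yau metrics with cone singularities along intersecting complex lines: the unstable case}, arXiv:2006.06065.
\bibitem{CW} X.-X. Chen and Y. Wang, {\it On the regularity problem of complex Monge--Amp\`ere equations with conical singularities}, Ann. Inst. Fourier 67 (2017).
\bibitem{CX} J. Cheng and Y. Xu, {\it Interior $W^{2,p}$ estimate for small perturbations to the complex Monge--Amp\`ere equation}, arXiv:2301.00940.
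\bibitem{Chi} Y.-Z. Chiang, {\it Examples of smooth solutions to degenerate complex Monge--Amp\`ere equations}, manuscript, National Taiwan University (2025).
\bibitem{CS} S.-K. Chiu and G. Sz\'ekelyhidi, {\it Higher regularity for singular K\"ahler--Einstein metrics}, arXiv:2202.11083.
\bibitem{DD} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, {\it H\"older continuous solutions to Monge--Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014).
\bibitem{Don} S. K. Donaldson, {\it K\"ahler metrics with cone singularities along a divisor}, arXiv:1102.1196.
\bibitem{GZ} V. Guedj and A. Zeriahi, {\it Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26 (2017).
\bibitem{GP} H. Guenancia and M. P\u{a}un, {\it Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
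\bibitem{GY} Y. Gui and H. Yin, {\it Schauder estimates on smooth and singular spaces}, Ann. Global Anal. Geom. 59 (2021).
\bibitem{GS} B. Guo and J. Song, {\it Schauder estimates for equations with cone metrics, I, II}, arXiv:1612.00075, arXiv:1809.03116.
\bibitem{JMR} T. Jeffres, R. Mazzeo and Y. Rubinstein, {\it K\"ahler--Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).
\bibitem{Kol} S. Ko\l odziej, {\it The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{LS} C. Li and S. Sun, {\it Conical K\"ahler--Einstein metric revisited}, arXiv:1207.5011.
\bibitem{YL} Y. Li, {\it Metric SYZ conjecture and non-archimedean geometry}, arXiv:2007.01384.
\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, {\it Geometric invariant theory}, third edition, Springer (1994), Chapter 2.
\bibitem{Sav} O. Savin, {\it Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
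\bibitem{SW} J. Song and X. Wang, {\it The greatest Ricci lower bound, conical Einstein metrics and Chern number inequality}, Geom. Topol. 20 (2016).
\bibitem{VdV} A. Van de Ven, {\it A property of algebraic varieties in complex projective spaces}, Colloque de G\'eom\'etrie Diff\'erentielle Globale (Bruxelles, 1958).
\bibitem{Yau} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
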